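\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\tr}{\mathcal L}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RS}{\hat{\mathbb C}}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\title[Stable spectral asymptotics of transfer operators]
{Stable spectral asymptotics of transfer operators for expanding circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the eigenvalues of the transfer operator, up to exponentially small relative errors, for an open class of analytic expanding circle maps. They follow two conjugate geometric progressions, whose ratio is the modulus of a complex torus attached to the map. We also obtain exponential lower bounds for trigonometric perturbations of linear maps, outside a polar set of amplitudes.
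\end{abstract}

\maketitle

\section{Introduction}

A chaotic map is often best understood through its transfer operator, the linear operator which describes how the map moves densities. The eigenvalues of this operator are the rates that appear in the long-time expansion of correlation functions. For analytic expanding circle maps they decay at least exponentially \cite{Ruelle}. Since the operator is far from normal, it is much harder to say how fast they really decay, or even whether there are infinitely many.

Let $\tau$ be such a map, with local inverse branches $\phi_1,\ldots,\phi_K$. Its transfer operator is
\begin{equation}\label{eq:L}
\tr f=\sum_{k=1}^K\phi_k'\cdot(f\circ\phi_k).
\end{equation}
Bandtlow, Just and Slipantschuk \cite{SBJ,BJS} computed the spectrum of $\tr$ when $\tau$ is a finite Blaschke product. The non-zero eigenvalues are the non-zero powers of $\mu$ and $\bar\mu$, where $\mu$ is the multiplier of the fixed point in the unit disk. Starting from these examples, Bandtlow and Naud \cite{BN} found a dense set of maps whose eigenvalues $\lambda_n$ satisfy $\limsup|\lambda_n|\exp(n^{1+\eps})>0$ for every $\eps>0$. Related lower bounds are known for generic weights \cite{Naud} and for a dense set of Anosov maps of the two-torus \cite{Jez}. Asymptotic formulae are known in some special cases, notably for the Gauss map \cite{Alk}.

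Blaschke products of a given degree form a finite-dimensional family, and perturbation theory follows only finitely many eigenvalues at a time. The results above therefore leave open whether an infinite spectrum can be stable, and what replaces the fixed point for a map that is not holomorphic in the disk. The aim of this article is to answer both questions for a natural class of maps.

Our main result (Theorem~\ref{thm:main}) concerns maps with a non-degenerate \emph{Koenigs structure} (Definition~\ref{defn:K}). Roughly, this means that inside the unit disk $\tau$ is conjugate along a closed curve to a linear contraction $w\mapsto qw$, and that the singularities of $\tau$ are hidden behind this curve or its image. No fixed point is required. For every such map the eigenvalues of $\tr$, counted with multiplicity, can be labelled by $\Z$ in such a way that
\[
\mu_n=q^n\bigl(1+O(\theta^n)\bigr),\qquad
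\mu_{-n}=\bar q^{\,n}\bigl(1+O(\theta^n)\bigr)\qquad(n\to+\infty)
\]
for some $\theta<1$. In particular, the Weyl law
\[
\#\{m:|\mu_m|\geq t\}=\frac{2\log t}{\log|q|}+O(1)\qquad(t\to0)
\]
holds. Moreover, the generalised eigenfunctions are complete. The hypothesis is stable under \emph{all} perturbations that are small on a fixed complex domain (Proposition~\ref{prop:open}). Thus the theorem applies to an infinite-dimensional neighbourhood of every expanding Blaschke product with $\mu\ne0$, and to open sets of rational maps with poles in the disk. We know of no earlier example of an open set of analytic expanding circle maps, in any such space, all of which have infinitely many eigenvalues.

The proof rests on a basis in which $\tr$ is a diagonal matrix times an exponentially localised perturbation of the identity. We start from a contour integral form of the duality used in \cite{BJS,BN}. The basis is a variant of the Faber basis, obtained by sewing two disks onto an annulus, as is done in conformal field theory \cite{Segal}. The number $q$ is an instance of Arnold's complex rotation number \cite[\S27]{Arnold}, see also \cite{Risler}.

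The standard examples $x\mapsto Kx+\eps\sin x$ have no Koenigs structure. For these, and for many other trigonometric families, we prove that there are infinitely many eigenvalues for all but countably many $\eps$, with an exponential lower bound outside a polar set (Theorem~\ref{thm:trig}). Here we combine the potential-theoretic method of \cite{Chr,BN} with an exact evaluation of a determinant.

These results fall short of a general theory. We do not prove that maps with a Koenigs structure are dense, and we obtain no asymptotic formula for the trigonometric families or for arbitrary rational maps.

Section~\ref{sec:maps} fixes the setting, and Section~\ref{sec:K} introduces Koenigs structures. In Section~\ref{sec:normal} we derive the normal form of $\tr$. From it we deduce the main result in Section~\ref{sec:spec}, where we also prove stability and give examples. Section~\ref{sec:trig} treats the trigonometric families.

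\section{Circle maps and transfer operators}\label{sec:maps}

We write $\D$ for the open unit disk, $\T$ for its boundary, $\RS$ for the Riemann sphere and $\iota(z)=1/\bar z$ for the reflection in $\T$. Jordan curves are oriented anticlockwise, unless they are taken as part of the boundary of a domain.

\begin{defn}
An \emph{analytic expanding circle map} is an analytic map $\tau\colon\T\to\T$ with $|\tau'|>1$ on $\T$. We always assume that $\tau$ preserves orientation, and denote its degree by $K\geq2$.
\end{defn}

A holomorphic extension of $\tau$ to a part of $\D$ will be continued meromorphically to the reflected part by $\tau\circ\iota=\iota\circ\tau$.

We identify a function $f$ with the one-form $\omega=f\,dz$. Then \eqref{eq:L} is the push-forward of forms under $\tau$, so it does not depend on the coordinate, and
\begin{equation}\label{eq:dual}
\int_\T g\,\tr\omega=\int_\T(g\circ\tau)\,\omega\qquad(g\in L^1(\T)).
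\end{equation}
The map $\omega\mapsto\omega^\dagger=\overline{\iota^*\omega}$ is an antilinear involution on holomorphic forms. It commutes with $\tr$, because $\iota$ commutes with $\tau$.

There are arbitrarily thin annuli $A\supset\T$ centred at $0$ such that $\tr$ is compact on the Hardy--Hilbert space $H^2(A)$, see \cite[Section~3]{BJS}. By the \emph{eigenvalues} of $\tr$ we mean its non-zero eigenvalues on this space, repeated according to algebraic multiplicity. When listed by decreasing modulus they are denoted by $\lambda_1,\lambda_2,\ldots$, with zeros appended if there are only finitely many. The following standard fact allows us to change the space.

\begin{lem}\label{lem:indep}
Let $L_1$ and $L_2$ be compact operators on Banach spaces $Y_1$ and $Y_2$. Suppose that $JL_1=L_2J$ for a bounded injection $J\colon Y_1\to Y_2$ with dense range. Then $L_1$ and $L_2$ have the same non-zero eigenvalues, with the same algebraic multiplicities.
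\end{lem}

\begin{proof}
Let $P_1$ and $P_2$ be the Riesz projections of $L_1$ and $L_2$ at a point $\lambda\neq0$. Then $JP_1=P_2J$. Hence $J$ maps the range of $P_1$ injectively onto a dense subspace of the range of $P_2$. Both ranges have finite dimension, so the dimensions agree.
\end{proof}

\section{Koenigs structures}\label{sec:K}

We now describe the class of maps to which the main result applies.

\begin{defn}\label{defn:K}
A \emph{Koenigs structure} for an analytic expanding circle map $\tau$ consists of a number $q$ with $0<|q|<1$, called its \emph{multiplier}, a map $\psi$ and a set $\Sigma$ with the following properties.
\begin{enumerate}[(i)]
\item The map $\psi$ is holomorphic and injective near the annulus $\{|q|\leq|w|\leq1\}$ and takes values in $\D$. Write $\Gamma_\rho=\psi(\{|w|=\rho\})$, and let $D$ and $D'$ be the domains inside $\Gamma_1$ and $\Gamma_{|q|}$. We require $\overline{D'}\subset D$.
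\item The set $\Sigma\subset\D\setminus\overline D$ is a finite, possibly empty, union of disjoint closed Jordan domains with smooth boundaries. The map $\tau$ extends holomorphically to a neighbourhood of the closure of $W=\D\setminus(\overline D\cup\Sigma)$.
\item We have $\tau(\partial\Sigma)\subset D'$ and
\begin{equation}\label{eq:schroeder}
\tau(\psi(w))=\psi(qw)\qquad(|w|=1).
\end{equation}
\end{enumerate}
Put $\Omega=\RS\setminus(\overline D\cup\iota(\overline D))$. The structure is \emph{non-degenerate} if $\tr\omega\neq0$ for every non-zero form $\omega$ that is holomorphic near $\overline\Omega$.
\end{defn}

Nothing is assumed about $\tau$ in the interior of $D$ or of $\Sigma$. It may have poles, essential singularities or a natural boundary there.

\begin{rem}\label{rem:torus}
Gluing the two boundary curves of $\overline D\setminus D'$ by $\tau$ yields the complex torus $\C^*/q^\Z$. Suppose that $\tau$ is a Blaschke product whose fixed point in $\D$ has multiplier $\mu\neq0$. By Koenigs' theorem \cite[\S8]{Milnor} there is a map $\psi$, holomorphic and injective near $\overline\D$ and with values in $\D$, such that $\tau(\psi(w))=\psi(\mu w)$. This gives a Koenigs structure with $q=\mu$ and $\Sigma=\emptyset$. We call $D=\psi(\D)$ a \emph{linearising disk}.
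\end{rem}

Fix a Koenigs structure. The lemmas of this section and the next do not use the inequality $|\tau'|>1$. We may therefore change the coordinate by an automorphism of $\D$ and assume that $0\in D'$. Then $\Omega$ is a bounded domain in $\C$. The maximum principle gives
\begin{equation}\label{eq:max}
\tau(W)\subset\D.
\end{equation}

Non-degeneracy is automatic in the two most important cases.

\begin{lem}\label{lem:nondeg}
A Koenigs structure is non-degenerate if $\Sigma=\emptyset$ or if $K=2$.
\end{lem}

\begin{proof}
Let $\omega$ be holomorphic near $\overline\Omega$ with $\tr\omega=0$. By \eqref{eq:dual} we have $\int_\T\omega=0$, so $\omega=dh$ with $h$ holomorphic near $\overline\Omega$. For a closed curve $\gamma$ put
\[
\mathcal A_\gamma(h)=\frac1{2i}\int_\gamma\bar h\,dh.
\]
This is unchanged if $h$ is replaced by a constant minus $h$. If $\gamma$ bounds a domain in which $h$ is holomorphic, it equals the area integral of $|h'|^2$ over that domain. We claim that
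\begin{equation}\label{eq:area}
\mathcal A_{\Gamma_1}(h)\geq0.
\end{equation}

By the argument principle, each $y\in\D\setminus\overline{D'}$ has $K$ preimages in $W$, counted with multiplicity. The sum of the values of $h$ at these preimages is holomorphic in $y$. Its differential near $\T$ is $\tr\omega$, so it is constant. Each $y\in\partial D'$ has one preimage on $\Gamma_1$ and $K-1$ preimages in $W$. Let $H(y)$ be the sum of the values of $h$ at the latter. Then $h+H\circ\tau$ is constant on $\Gamma_1$, and therefore $\mathcal A_{\Gamma_1}(h)=\mathcal A_{\partial D'}(H)$.

If $\Sigma=\emptyset$, then every point of $D'$ has $K-1$ preimages in $W$. Thus $H$ is holomorphic in $D'$, and \eqref{eq:area} follows.

If $K=2$, the preimages of $\partial D'$ in $W$ form an analytic Jordan curve $\Gamma'$, which $\tau$ maps bijectively onto $\partial D'$. The set $\tilde W=\{z\in W:\tau(z)\notin\overline{D'}\}$ is mapped properly onto $\D\setminus\overline{D'}$. Hence each of its components accumulates on $\T$. As $\tilde W$ contains a collar of $\T$, it is connected and lies outside $\Gamma'$. It is adjacent to both $\Gamma_1$ and $\Gamma'$. Consequently $\tau$ preserves the orientation of $\Gamma'$, and the domain inside $\Gamma'$ is contained in $\Omega$. So $\mathcal A_{\partial D'}(H)=\mathcal A_{\Gamma'}(h)\geq0$, which proves \eqref{eq:area} in this case too.

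The same argument applies to the primitive $h^\dagger=\overline{h\circ\iota}$ of $\omega^\dagger$. On $\T$ we have $h^\dagger=\bar h$, so $\mathcal A_\T(h^\dagger)=-\mathcal A_\T(h)$. Stokes' theorem now gives
\[
\iint_{\Omega\cap\D}\bigl(|h'|^2+|(h^\dagger)'|^2\bigr)
=-\mathcal A_{\Gamma_1}(h)-\mathcal A_{\Gamma_1}(h^\dagger)\leq0.
\]
Hence $\omega=0$.
\end{proof}

We now choose $r<1$ so close to $1$ that the following hold:
\begin{enumerate}[(a)]
\item $|q|<r^2$, and $\tau(\partial\Sigma)$ lies inside $\Gamma_{r|q|}$;
\item $\psi$ is holomorphic and injective near $\{r^2|q|\leq|w|\leq r^{-2}\}$, with values in $\D\setminus\Sigma$;
\item $\tau$ is holomorphic near $\psi(\{r^2\leq|w|\leq r^{-2}\})$, so that \eqref{eq:schroeder} holds on this annulus.
\end{enumerate}
Let $G$ be the domain bounded by $\Gamma_{1/r}$, $\partial\Sigma$ and their reflections. Its closure is a compact subset of $\Omega$. For $\omega=f\,dz$ we write $\|\omega\|_*=\sup_{\partial G}|f|$.

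\begin{lem}\label{lem:cauchy}
Let $\omega=f\,dz$ be holomorphic in $\Omega$. Then $\tr f$ extends holomorphically to the annulus between $\Gamma_{|q|/r}$ and its reflection, which contains $\overline\Omega$. On this annulus,
\begin{equation}\label{eq:cauchy}
\tr f(y)=\frac1{2\pi i}\int_{\partial G}\frac{f(z)}{\tau(z)-y}\,dz.
\end{equation}
\end{lem}

\begin{proof}
Let $y\in\T$. By \eqref{eq:max} and reflection, the only solutions of $\tau(z)=y$ in $G$ are the $K$ solutions on $\T$. The integrand is regular at the poles of $\tau$, so \eqref{eq:cauchy} follows from the residue theorem. The annulus in the statement does not meet $\tau(\partial G)$, so the right-hand side is holomorphic there.
\end{proof}

\section{Normal form}\label{sec:normal}

The purpose of this section is to find a basis in which $\tr$ is almost diagonal. For a form $\omega$ holomorphic in $\Omega$ we define
\[
\ell_m(\omega)=\frac1{2\pi i}\int_{|w|=1/r}w^m\,\psi^*\omega\quad(m\geq0),\qquad
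\ell_{-m}(\omega)=\overline{\ell_m(\omega^\dagger)}\quad(m\geq1).
\]
We also put $q_m=q^m$ and $q_{-m}=\bar q^{\,m}$ for $m\geq0$. The linear functionals $\ell_m$ are approximate left eigenvectors of $\tr$.

\begin{lem}\label{lem:left}
There is a constant $C$ such that, for all $m\in\Z$ and all $\omega$ holomorphic in $\Omega$,
\[
|\ell_m(\tr\omega)-q_m\ell_m(\omega)|\leq C\,(r|q|)^{|m|}\,\|\omega\|_*.
\]
\end{lem}

\begin{proof}
Since $\tr$ commutes with $\dagger$, we may assume $m\geq0$. Let $\Phi=\psi^{-1}$. By Lemma~\ref{lem:cauchy} we can compute $\ell_m(\tr\omega)$ on $\Gamma_1$. Fubini's theorem gives
\[
\ell_m(\tr\omega)=-\frac1{2\pi i}\int_{\partial G}f(z)\,P_m(\tau(z))\,dz,
\qquad
P_m(x)=\frac1{2\pi i}\int_{\Gamma_1}\frac{\Phi(y)^m}{y-x}\,dy.
\]
Let $x\in\tau(\partial G)$,, and move the contour in $P_m(x)$ from $\Gamma_1$ to $\Gamma_{r|q|}$. We cross the pole $y=x$ exactly when $x$ lies on $\tau(\Gamma_{1/r})=\Gamma_{|q|/r}$, and the residue is then $\Phi(x)^m$. The integral over the new contour is $O((r|q|)^m)$, because the compact set $\tau(\partial G)\subset\RS$ does not meet $\Gamma_{r|q|}$. As part of $\partial G$ the curve $\Gamma_{1/r}$ is oriented clockwise. Hence
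\[
\ell_m(\tr\omega)=\frac1{2\pi i}\int_{\Gamma_{1/r}}(\Phi\circ\tau)^m\,\omega+O\bigl((r|q|)^m\|\omega\|_*\bigr).
\]
The assertion follows, since $\Phi\circ\tau=q\Phi$ on $\Gamma_{1/r}$.
\end{proof}

\begin{lem}\label{lem:kernel}
Let $\omega=f\,dz$ be holomorphic in $\Omega$ with $\tr\omega=0$. Then $f$ extends holomorphically to the annulus $\Omega^+\supset\overline\Omega$ between $\Gamma_{\sqrt r}$ and its reflection, and $|f|\leq C\|\omega\|_*$ there.
\end{lem}

\begin{proof}
Write $\psi^*\omega=\sum_{j\in\Z}c_jw^j\,dw$ for $1<|w|<r^{-2}$. Lemma~\ref{lem:left} shows that $c_{-m-1}=\ell_m(\omega)=O(r^m\|\omega\|_*)$ for $m\geq0$. Cauchy's estimate on $|w|=1/r$ gives $c_j=O(r^j\|\omega\|_*)$ for $j\geq0$. So the series converges for $r<|w|<1/r$ and is $O(\|\omega\|_*)$ on $|w|=\sqrt r$. The same holds for $\omega^\dagger$, and the maximum principle completes the proof.
\end{proof}

\begin{rem}\label{rem:uniform}
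The constants in the last two lemmas depend only on $r$, on bounds for $\psi'$, $1/\psi'$ and the length of $\partial G$, on the distance from $0$ to $\Omega^+$, and on the distance from $\tau(\partial G)$ to $\Gamma_{r|q|}$.
\end{rem}

Next we construct the basis dual to the functionals $\ell_m$.

\begin{lem}\label{lem:basis}
\begin{enumerate}[(a)]
\item If $\omega$ is holomorphic in $\Omega$ and $\ell_m(\omega)=0$ for all $m\in\Z$, then $\omega=0$.
\item There are forms $\omega_n$, $n\in\Z$, holomorphic near $\overline\Omega$, with $\ell_m(\omega_n)=\delta_{mn}$. On each compact subset of $\Omega$ they tend to zero exponentially fast as $|n|\to\infty$, and $\|\omega_n\|_*\leq Cr^{|n|/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\psi_+=\psi$ and $\psi_-(w)=\iota(\psi(\bar w))$. Take the annulus between $\Gamma_r$ and its reflection, and two copies $\Delta_\pm$ of the disk $\{|w|<r^{-2}\}$. Attach $\Delta_\pm$ to the annulus along $\{r<|w|<r^{-2}\}$ by means of $\psi_\pm$. The result is a compact Riemann surface $X$ of genus zero, which is isomorphic to $\RS$ by the uniformisation theorem.

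For $m\geq1$, the number $\ell_{\pm m}(\omega)$ is the coefficient of $w^{-m-1}dw$ in the Laurent expansion of $\omega$ in $\Delta_\pm$. The coefficient of $w^{-1}dw$ is $\pm\ell_0(\omega)$, by Cauchy's theorem. If all of these vanish, then $\omega$ extends to a holomorphic form on $X$, and so it is zero. This proves (a).

Let $\omega_0$ be the meromorphic form on $X$ whose only poles are simple poles at the centres of $\Delta_\pm$, with residues $\pm1$. For $n\geq1$ let $\omega_{\pm n}$ be the meromorphic form whose only pole is at the centre of $\Delta_\pm$, with principal part $w^{-n-1}dw$. Then $\ell_m(\omega_n)=\delta_{mn}$.

To estimate $\omega_n$ for $n\geq1$, choose an isomorphism $\zeta\colon X\to\RS$ with its pole at the centre of $\Delta_-$. Let $1<\rho<r^{-2}$. Outside the disk $\{|w|\leq\rho\}\subset\Delta_+$ we have
\[
\omega_n=\left(\frac1{2\pi i}\int_{|w|=\rho}\frac{w^{-n-1}\,dw}{\zeta-\zeta(w)}\right)d\zeta.
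\]
This is $O(\rho^{-n})$ on compact subsets of $\Omega$ which avoid that disk. Every compact subset of $\Omega$ does so for some $\rho>1$, and for $\partial G$ we may take $\rho=r^{-1/2}$. Negative indices are treated in the same way.
\end{proof}

Let $\HH$ be the space of forms holomorphic in $\Omega$ for which
\[
\|\omega\|^2=\sum_{m\in\Z}|\ell_m(\omega)|^2<\infty.
\]
By Lemma~\ref{lem:basis} it is a Hilbert space with orthonormal basis $(\omega_n)$, and convergence in $\HH$ implies locally uniform convergence in $\Omega$. It contains all forms holomorphic near $\overline\Omega$, since their coefficients $\ell_m$ decay exponentially. Let $Q$ be the diagonal operator $Q\omega_n=q_n\omega_n$, and put $\theta=\sqrt r$. Note that $|q|<\theta<1$.

\begin{prop}\label{prop:normal}
The operator $\tr$ is of trace class on $\HH$, and has the same eigenvalues there as on $H^2(A)$. It factorises as
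\[
\tr=Q(I+E),
\]
where the matrix entries of $E$ satisfy $|E_{mn}|\leq C\theta^{|m|+|n|}$. If the Koenigs structure is non-degenerate, then $I+E$ is invertible.
\end{prop}

\begin{proof}
Put $E_{mn}=q_m^{-1}\ell_m(\tr\omega_n)-\delta_{mn}$. Lemmas~\ref{lem:left} and~\ref{lem:basis} give $|E_{mn}|\leq Cr^{|m|}r^{|n|/2}$. By Lemma~\ref{lem:cauchy} the functionals $\ell_m\circ\tr$ are continuous on $\HH$, so the factorisation holds on all of $\HH$. Both $Q$ and $E$ are of trace class.

Take $A$ with $\overline A\subset\Omega$. The restriction map $\HH\to H^2(A)$ is bounded and injective, and it has dense range by Runge's theorem. So the eigenvalues agree by Lemma~\ref{lem:indep}.

Finally, suppose that $(I+E)\omega=0$. Then $\tr\omega=0$, and $\omega$ is holomorphic near $\overline\Omega$ by Lemma~\ref{lem:kernel}. Non-degeneracy gives $\omega=0$. As $E$ is compact, $I+E$ is invertible.
\end{proof}

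\section{Spectrum for maps with a Koenigs structure}\label{sec:spec}

With the normal form in hand, we can compare the spectrum of $\tr$ with that of $Q$.

\begin{theorem}\label{thm:main}
Let $\tau$ be an analytic expanding circle map with a Koenigs structure of multiplier $q$. Assume that the structure is non-degenerate, which is always the case if $\Sigma=\emptyset$ or $K=2$. Then the following hold.
\begin{enumerate}[(a)]
\item For all large $n$, the operator $\tr$ has exactly $2n+1$ eigenvalues of modulus greater than $|q|^{n+1/2}$.
\item The eigenvalues can be labelled $(\mu_m)_{m\in\Z}$ in such a way that
\[
\mu_m=q_m\bigl(1+O(\theta^{|m|})\bigr)\qquad(|m|\to\infty).
\]
In particular, $\lim_{n\to\infty}|\lambda_n|^{1/n}=|q|^{1/2}$.
\item Let $\Pi_n$ be the spectral projection of $\tr$ onto the eigenvalues in (a). Then $\Pi_n\omega\to\omega$ in $\HH$ for every $\omega\in\HH$.
\end{enumerate}
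\end{theorem}

\begin{proof}
For $\lambda\neq0$ different from all $q_m$, Proposition~\ref{prop:normal} gives
\begin{equation}\label{eq:factor}
\lambda-\tr=(\lambda-Q)\bigl(I+E-R(\lambda)\bigr),\qquad R(\lambda)=\lambda(\lambda-Q)^{-1}E.
\end{equation}
We first show that $R(\lambda)$ is small when $\lambda$ is small and not too close to any $q_m$.

Let $Z_n=\{|q|^{n+1/2}\leq|\lambda|\leq|q|^{n-1/2}\}$ and $\delta_0=1-|q|^{1/2}$. For $0<\delta\leq\delta_0$, let $Z_n(\delta)$ be $Z_n$ with the open disks of radius $\delta|q|^n$ about $q_n$ and $q_{-n}$ removed. It contains both boundary circles of $Z_n$. For $\lambda\in Z_n(\delta)$,
\[
\frac{|\lambda|}{|\lambda-q_m|}\leq
\begin{cases}
C|q|^{n-|m|}&\text{if }|m|<n,\\
C/\delta&\text{if }|m|=n,\\
C&\text{if }|m|>n.
\end{cases}
\]
The trace norm of a matrix is at most the sum of the moduli of its entries. Since $|q|<\theta$, we obtain
\begin{equation}\label{eq:small}
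\|R(\lambda)\|_1\leq C\sum_{m\in\Z}\frac{|\lambda|}{|\lambda-q_m|}\,\theta^{|m|}\leq\frac{C_1\theta^n}{\delta}
\qquad(\lambda\in Z_n(\delta)),
\end{equation}
with $C_1$ independent of $n$ and $\delta$.

Now consider the Fredholm determinants
\[
d(\lambda)=\det(I-\lambda^{-1}\tr),\qquad d_0(\lambda)=\prod_{m\in\Z}(1-\lambda^{-1}q_m).
\]
Both are holomorphic in $\RS\setminus\{0\}$, and the zeros of $d$ are the eigenvalues of $\tr$, with multiplicity; see \cite[Chapter~3]{Simon} for the properties of determinants used here. By \eqref{eq:factor},
\[
d(\lambda)=d_0(\lambda)\det\bigl(I+E-R(\lambda)\bigr).
\]
The number $c=\det(I+E)$ is non-zero by Proposition~\ref{prop:normal}. The determinant is continuous in the trace norm, so there is $\eta>0$ such that $\|R\|_1\leq\eta$ implies $|\det(I+E-R)-c|<|c|$. Put $\delta_n=C_1\theta^n/\eta$, which is less than $\delta_0$ for large $n$. Then \eqref{eq:small} yields
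\[
|d-c\,d_0|<|c\,d_0|\qquad\text{on }Z_n(\delta_n).
\]
Rouch\'e's theorem, applied to the disk $\{|\lambda|>|q|^{n+1/2}\}\subset\RS$, proves (a). The same inequality shows that $d$ has no zeros in $Z_n(\delta_n)$. By Rouch\'e's theorem again, $d$ and $d_0$ have equally many zeros in each component of the union of the two removed disks. Hence $Z_n$ contains exactly two eigenvalues, and they can be named $\mu_{\pm n}$ so that $|\mu_{\pm n}-q_{\pm n}|\leq3\delta_n|q|^n$. By (a), the number of remaining eigenvalues equals the number of remaining indices. This proves (b).

For (c), let $|\lambda|=|q|^{n+1/2}$ and apply \eqref{eq:small} with $\delta=\delta_0$. Since $\|(\lambda-Q)^{-1}\|\leq C/|\lambda|$, it follows from \eqref{eq:factor} that
\[
(\lambda-\tr)^{-1}=(I+E)^{-1}(\lambda-Q)^{-1}+O(\theta^n/|\lambda|)
\]
in operator norm. Integration over the circle gives
\[
I-\Pi_n=(I+E)^{-1}S_n+O(\theta^n),
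\]
where $S_n$ is the orthogonal projection onto the span of the $\omega_m$ with $|m|>n$. As $S_n\to0$ strongly, (c) follows.
\end{proof}

\begin{rem}
By (c) and \eqref{eq:dual}, for $\omega\in\HH$, $g\in L^1(\T)$ and every $k\geq0$,
\[
\int_\T(g\circ\tau^k)\,\omega=\lim_{n\to\infty}\int_\T g\,\tr^k\Pi_n\omega.
\]
Thus the expansion of these correlation functions in the eigenvalues converges at every time $k$, and has no remainder.
\end{rem}

We now show that the hypotheses of the theorem define an open set of maps. The argument is the usual quasiconformal construction of the complex rotation number.

\begin{prop}\label{prop:open}
Let $\tau$ have a non-degenerate Koenigs structure with multiplier $q$, and let $\tau$ be holomorphic in a neighbourhood $U$ of $\overline W$. Every circle map $\tilde\tau$ which is holomorphic in $U$ and sufficiently close to $\tau$, uniformly on $U$, is expanding and has a non-degenerate Koenigs structure. Its multiplier $\tilde q$ tends to $q$ as $\tilde\tau\to\tau$.
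\end{prop}

\begin{proof}
Expansion follows from Cauchy's estimates. Let $\mathbb A=\{|q|\leq|w|\leq1\}$. Choose an open annulus $V\supset\T$ centred at $0$, so thin that $\overline V$ and $q\overline V$ are disjoint, that $\psi(\overline V)\subset U$, and that $\psi$ is holomorphic and injective near the closure of $Y=V\cup\mathbb A\cup qV$.

The map $\sigma=\psi^{-1}\circ\tilde\tau\circ\psi$ is defined near $\overline V$ and tends to $w\mapsto qw$ there as $\tilde\tau\to\tau$. With a fixed cut-off function we obtain a smooth map $\chi$ near $\overline Y$ such that
\[
\chi(w)=w\quad(w\in V),\qquad\chi(w)=\sigma(w/q)\quad(w\in qV),
\]
and $\chi$ tends to the identity in $C^1$. For $\tilde\tau$ close to $\tau$ it is therefore a quasiconformal embedding of $Y$. Its Beltrami coefficient is small and vanishes on $V\cup qV$. Hence this coefficient extends from $Y$ to a Beltrami coefficient on $\C^*$ that is invariant under $w\mapsto qw$. Let $\varphi$ be the quasiconformal homeomorphism of $\RS$ with this coefficient which fixes $0$, $1$ and $\infty$ \cite{AB}. It tends to the identity as $\tilde\tau\to\tau$.

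The map $w\mapsto\varphi(q\varphi^{-1}(w))$ is conformal and fixes $0$ and $\infty$. So $\varphi(qw)=\tilde q\varphi(w)$, where $\tilde q=\varphi(q)\to q$. The map $\tilde\psi=\psi\circ\chi\circ\varphi^{-1}$ is holomorphic and injective on $\varphi(Y)$, and tends to $\psi$ locally uniformly on $Y$. For $w\in V$,
\[
\tilde\tau\bigl(\tilde\psi(\varphi(w))\bigr)=\psi(\sigma(w))=\psi(\chi(qw))=\tilde\psi\bigl(\tilde q\varphi(w)\bigr).
\]
The other conditions of Definition~\ref{defn:K} are open. Thus $(\tilde q,\tilde\psi,\Sigma)$ is a Koenigs structure for $\tilde\tau$.

It remains to prove non-degeneracy. We can use one value of $r$ for all $\tilde\tau$ close to $\tau$, and by Remark~\ref{rem:uniform} the constant in Lemma~\ref{lem:kernel} is then uniform. Suppose that the structures are degenerate along a sequence $\tau_j\to\tau$. Choose forms $\omega^{(j)}$ annihilated by the transfer operators of $\tau_j$, normalised by $\|\omega^{(j)}\|_*=1$ for the respective structures. By Lemma~\ref{lem:kernel} they are uniformly bounded on a fixed neighbourhood of $\overline\Omega$. A subsequence converges there, locally uniformly, to a form $\omega$ with $\|\omega\|_*=1$ and $\tr\omega=0$. This contradicts the non-degeneracy of the structure for $\tau$.
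\end{proof}

\begin{cor}\label{cor:blaschke}
Let $B$ be an expanding finite Blaschke product whose fixed point in $\D$ has non-zero multiplier. Let $D$ be a linearising disk and $S$ a compact subset of $B^{-1}(B(D))$. Then there is $\eta>0$ such that Theorem~\ref{thm:main} applies to every analytic circle map $\tau$ which extends holomorphically to $\D\setminus S$ and satisfies $|\tau-B|<\eta$ there.
\end{cor}

\begin{proof}
Since $B$ is injective near $\overline D$, the disk $D$ is a component of $B^{-1}(B(D))$, and the closures of the other components do not meet $\overline D$. These components are simply connected by the maximum principle. So we can choose $\Sigma$ inside them, with $S\setminus D$ in its interior. Together with the map $\psi$ of Remark~\ref{rem:torus}, this gives a Koenigs structure for $B$ with $\overline W\cap S=\emptyset$. Non-degeneracy does not involve $\Sigma$, so it holds by Lemma~\ref{lem:nondeg}. By reflection, $\tau$ is close to $B$ on a fixed neighbourhood of $\overline W$, and Proposition~\ref{prop:open} applies.
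\end{proof}

Most of these maps are not smoothly conjugate to Blaschke products. Indeed, their multipliers at any finite number of periodic orbits on $\T$ can be varied independently, whereas Blaschke products of degree $K$ depend on finitely many parameters. We close the section with two explicit families.

\begin{example}
Put $b_c(z)=(z-c)/(1-\bar cz)$. Fix $c\in\D\setminus\{0\}$ and consider
\[
\tau(z)=z\,\frac{b_{c_1}(z)\,b_{c_2}(z)}{b_{c_3}(z)},
\]
with $c_1,c_2,c_3$ distinct and close to $c$. This is a rational map of degree four with a pole in $\D$, and it covers $\T$ twice. Let $\Sigma$ be a small closed disk about $c$. On $\D\setminus\Sigma$ the map is close to the Blaschke product $zb_c(z)$, which sends $c$ to its fixed point $0$. The linearising map of $\tau$ at $0$ is close to that of $zb_c(z)$, and so it defines a Koenigs structure. Since $K=2$, Theorem~\ref{thm:main} applies, with
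\[
q=\tau'(0)=-c_1c_2/c_3.
\]
For these maps the formula of \cite{BJS} thus remains valid up to exponentially small relative errors.
\end{example}

\begin{example}
Let $\mu\in\D\setminus\{0\}$, let $B(z)=z(\mu-z)/(1-\bar\mu z)$ be the map studied in \cite{SBJ}, and put
\[
\tau_\eps(z)=B(z)\exp\bigl(\eps(z-z^{-1})/2\bigr)\qquad(\eps\in\mathbb R).
\]
The fixed point $0$ has now become an essential singularity. Corollary~\ref{cor:blaschke}, with $S$ a small disk about $0$, shows that Theorem~\ref{thm:main} applies for \emph{every} small $\eps$.

The construction in Proposition~\ref{prop:open} depends differentiably on $\eps$ by \cite{AB}, so we can compute $q=q(\eps)$ to first order. Let $\Phi_\eps=\psi_\eps^{-1}$ and $\Phi=\Phi_0$. Take the logarithmic derivative of $\Phi_\eps\circ\tau_\eps=q(\eps)\Phi_\eps$ at $\eps=0$, and integrate over $\Gamma_1$ against the $B$-invariant form $d\Phi/\Phi$. The terms containing $\partial_\eps\Phi_\eps$ cancel, and we are left with
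\[
\frac{q'(0)}\mu=\frac1{2\pi i}\int_{\Gamma_1}\frac{B(z)\,\Phi'(B(z))}{\Phi(B(z))}\,\frac{z-z^{-1}}2\,\frac{\Phi'(z)}{\Phi(z)}\,dz.
\]
Up to a constant factor, $\Phi(z)=z+\frac{|\mu|^2-1}{\mu(1-\mu)}z^2+\cdots$. Taking the residue at $0$ gives
\[
q(\eps)=\mu+\frac{(1-|\mu|^2)(1+\mu)}{2(1-\mu)}\,\eps+o(\eps).
\]
\end{example}

\section{Spectrum for trigonometric perturbations of linear maps}\label{sec:trig}

Let $K\geq2$ and $b\in\mathbb R$, and let $p$ be a real trigonometric polynomial of degree $k\geq1$. We consider
\[
T_\eps(x)=Kx+b+\eps p(x),\qquad\tau_\eps(e^{ix})=e^{iT_\eps(x)},
\]
for $\eps$ in the open interval $I$ on which $\min T_\eps'>1$.

For $\eps\neq0$ these maps have no Koenigs structure. The essential singularity $0$ would have to lie in $D$ or in $\Sigma$, and the image of any Jordan curve around $0$ winds $K$ times around $0$. In the first case $\tau_\eps(\Gamma_1)$ could not be a Jordan curve traversed once. In the second case we would have $0\in D'$, which is disjoint from $\Sigma$. A different argument nevertheless gives a lower bound. Recall that polar sets have Hausdorff dimension zero.

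\begin{theorem}\label{thm:trig}
Suppose that $k$ is coprime to $K$.
\begin{enumerate}[(a)]
\item For all but countably many $\eps\in I$, the transfer operator of $\tau_\eps$ has infinitely many eigenvalues.
\item For all $\eps\in I$ outside a polar set, $\limsup_{n\to\infty}|\lambda_n|^{1/n}>0$.
\end{enumerate}
\end{theorem}

The proof relies on the following determinant. For integers $n,m\geq1$ put $F_{nm}=n^j/j!$ if $j=(Kn-m)/k$ is a non-negative integer, and $F_{nm}=0$ otherwise. Let $D_N=\det(F_{nm})_{n,m=1}^N$.

\begin{lem}\label{lem:det}
If $k$ is coprime to $K$, there is $C$ such that $|D_N|\geq e^{-CN^2}$ for all positive multiples $N$ of $k$.
\end{lem}

\begin{proof}
Write $N=kL$. For $1\leq a\leq k$ consider the columns $m=a+k(i-1)$ with $1\leq i\leq L$. Their non-zero entries lie in the rows $n$ with $Kn\equiv a\pmod k$, and by coprimality there are $L$ such rows. So $D_N$ is, up to sign, a product of $k$ determinants of size $L$.

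Fix $a$, and put $J_n=(Kn-a)/k\geq0$ for these rows. Then
\[
F_{n,a+k(i-1)}=\frac{n^{J_n}}{J_n!}\prod_{l=0}^{i-2}\frac{J_n-l}n
=\frac{n^{J_n}}{J_n!}\prod_{l=0}^{i-2}\left(\frac Kk-\frac{a/k+l}n\right).
\]
This includes the case $i-1>J_n$, in which both sides vanish. The last product is a polynomial of degree $i-1$ in $1/n$. By Vandermonde's formula, the determinant of the block has modulus
\[
\prod_n\frac{n^{J_n}}{J_n!}\cdot\prod_{i=1}^L\prod_{l=0}^{i-2}\left(\frac ak+l\right)\cdot\prod_{n<n'}\frac{n'-n}{nn'}.
\]
Since $J_n\leq Kn$, we have $n^{J_n}/J_n!\geq K^{-Kn}$, so the first factor is at least $e^{-CN^2}$. By Stirling's formula the second factor is at least $\exp(\frac12L^2\log L-CL^2)$. The third is at least
\[
N^{-L(L-1)}\prod_{i=1}^L(i-1)!\geq\exp\bigl(-\tfrac12L^2\log L-CL^2\bigr).
\]
The logarithmic terms cancel, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trig}]
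It suffices to treat $\eps$ in a compact interval $I_0\subset I$ containing $0$. There are $\kappa>1$, $\rho>0$ and a connected complex neighbourhood $\mathcal U$ of $I_0$ such that
\[
\pm\operatorname{Im}T_\eps(x\pm i\rho)\geq\kappa\rho\qquad(x\in\mathbb R,\ \eps\in\mathcal U).
\]
By \eqref{eq:dual}, the matrix of $\tr$ on the forms $e^{imx}dx$ is
\[
M_{nm}(\eps)=\frac1{2\pi}\int_0^{2\pi}e^{i(mx-nT_\eps(x))}\,dx.
\]
Shifting the contour gives $|M_{nm}|\leq e^{\rho|m|-\kappa\rho|n|}$. Fix $\kappa_1\in(1,\kappa)$. On the space $\ell^2(\Z)$ with weights $e^{\kappa_1\rho|m|}$, the normalised entries are then bounded by $e^{-\gamma(|m|+|n|)}$ for some $\gamma>0$, uniformly in $\mathcal U$. For real $\eps$, Lemma~\ref{lem:indep} shows that this trace class matrix has the same eigenvalues as $\tr$.

We have $M_{0m}=\delta_{0m}$, so deleting the row and column of index $0$ removes one eigenvalue $1$. The elementary symmetric function of degree $2N$ of the other eigenvalues is
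\[
a_N(\eps)=\sum_{S\subset\Z\setminus\{0\},\ |S|=2N}\ \sum_{\pi}\operatorname{sgn}(\pi)\prod_{n\in S}M_{n,\pi(n)}(\eps),
\]
where $\pi$ runs over the permutations of $S$. The bound on the entries shows that the series converges uniformly. Hence $a_N$ is holomorphic in $\mathcal U$, and $|a_N|\leq C^N$ there.

Let $N$ be a multiple of $k$. We compute the leading term of $a_N$ at $\eps=0$. Expanding the exponential,
\[
M_{nm}=e^{-inb}\sum_{j\geq0}\frac{(-in\eps)^j}{j!}\,\widehat{p^j}(Kn-m).
\]
So $M_{nm}$ vanishes to order at least $|Kn-m|/k$. The term indexed by $S$ and $\pi$ therefore vanishes to order at least
\[
\frac1k\sum_{n\in S}\bigl(K|n|-|\pi(n)|\bigr)=\frac{K-1}k\sum_{n\in S}|n|\geq\frac{(K-1)N(N+1)}k=:\nu.
\]
It can contribute to the coefficient of $\eps^\nu$ only if $S=\{\pm1,\ldots,\pm N\}$, the permutation $\pi$ preserves signs, and each $j=(K|n|-|\pi(n)|)/k$ is a non-negative integer. In that case the relevant Fourier coefficient of $p^j$ is $\hat p(k)^j$ for $n>0$ and $\hat p(-k)^j$ for $n<0$. On each of the two halves of $S$ the exponents $j$ add up to $\nu/2$, whatever $\pi$ is. Hence the coefficient of $\eps^\nu$ in $a_N$ has modulus $|\hat p(k)|^\nu D_N^2$. Lemma~\ref{lem:det} and Cauchy's estimate give, for a fixed small $\eta>0$,
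\begin{equation}\label{eq:lower}
\max_{|\eps|=\eta}|a_N(\eps)|\geq e^{-CN^2}.
\end{equation}

In particular, each of these functions $a_N$ has only countably many zeros. If $\eps$ is not a zero of any of them, then there are infinitely many eigenvalues. This proves (a).

For (b), the functions $u_N=N^{-2}\log|a_N|$, with $k\mid N$, are subharmonic and uniformly bounded above on $\mathcal U$. By the Brelot--Cartan theorem, $u=\limsup u_N$ agrees outside a polar set with a function $u^*\geq u$ that is subharmonic or identically $-\infty$. In the latter case Hartogs' lemma would give $u_N\to-\infty$ locally uniformly, contrary to \eqref{eq:lower}; see \cite[Sections~3.4 and~3.5]{Ransford} for these facts. Hence $u>-\infty$ outside a polar set.

Suppose, on the other hand, that $|\lambda_n|^{1/n}\to0$ for some $\eps\in I_0$. For every $\delta\in(0,1)$ we then have $|\lambda_n|\leq C_\delta\delta^n$, and so
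\[
|a_N(\eps)|\leq C_\delta^{2N}\,\delta^{N(2N+1)}\prod_{j\geq1}(1-\delta^j)^{-1}.
\]
Thus $u(\eps)\leq2\log\delta$ for every $\delta$, that is, $u(\eps)=-\infty$. This proves (b).
\end{proof}

\begin{example}
The theorem applies to $x\mapsto Kx+b+\eps\sin x$ for all $K\geq2$ and $b\in\mathbb R$, on the whole expanding range $|\eps|<K-1$. The exceptional set is not empty, since for $\eps=0$ the only eigenvalue is $1$ \cite{BJS}. We do not know whether it contains any other point.
\end{example}

\end{document}
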